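\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
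\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{Computing pyramid partition generating functions from a crepant resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the non-commutative Donaldson--Thomas partition function of a Calabi--Yau threefold singularity from the curve counts of a crepant resolution, without the hard Lefschetz condition. The result covers the pyramid partitions of every consistent dimer model, where the input is the topological vertex, and the orbifolds $[\bbC^3/G]$ for every finite $G\subset SL_3(\bbC)$. The partition function of the resolution, summed over twists by compact divisors, has poles. Exactly one periodic change of variables removes them, and what remains is one of the two factors of the non-commutative partition function. All invariants are Euler characteristics.
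\end{abstract}

\maketitle

\section{Introduction}

Give the box $(a,b,c)$ of a plane partition the colour $a+b+c \bmod 3$, and record the number of boxes of colour $j$ in the exponent of $y_j$. The resulting series
\[
1+y_0+3y_0y_1+3y_0y_1^2+3y_0y_1y_2+\cdots
\]
is, up to signs, the non-commutative Donaldson--Thomas partition function of $\bbC^3/\bbZ_3$. No product formula for it is known. The corresponding series $Z$ for the conifold counts pyramid partitions, and here Young \cite{Yo} proved a conjecture of Kenyon and Szendr\H{o}i \cite{Sz} which can be written
\begin{equation}\label{eq:young}
Z=\frac{Z_X(Q,q)\,Z_X(Q^{-1},q)}{M(q)^{e(X)}},\qquad M(q)=\prod_{n\ge1}(1-q^n)^{-n}.
\end{equation}
Here $X$ is the resolved conifold, $Z_X$ counts its ideal sheaves, and $e$ denotes the Euler characteristic. Young asked which other singular threefolds are related to their resolutions in this way.

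The answer is known when the fibres of the resolution have dimension at most one, which for orbifolds is the \emph{hard Lefschetz} condition. In that case \eqref{eq:young} and its global versions have been established in increasing generality \cite{YB,NN,Na,To1,Ca,BCR}; see \cite{AOVY} for a physical derivation. If $X$ contains compact divisors, as the resolution of $\bbC^3/\bbZ_3$ does, then \eqref{eq:young} cannot be right as it stands. The series $Z$ has an extra variable for each such divisor, and $Z_X$ can have negative powers of the $y_j$. This case is a long-standing problem (see \cite{BHZ}). We prove the formula that replaces \eqref{eq:young}.

Let $\pi:X\to Y$ be a projective birational morphism from a smooth complex threefold with trivial canonical bundle to a normal affine variety. Let $\cP=\bigoplus_{j\in J}P_j$ be a tilting bundle on $X$, and put $A=\End\cP$. We use $R\Hom(\cP,-)$ to identify complexes of coherent sheaves with complexes of finitely generated $A$-modules. A complex $E$ is \emph{compact} if its support is proper. It then has a dimension vector $[E]=(\chi(P_j,E))_j\in\bbZ^J$ and a first Chern class $D(E)$, which is an integer combination of the finitely many compact prime divisors. Write $e_j$ for the basis of $\bbZ^J$, $\delta$ for the dimension vector of a point, and $I\subseteq J$ for the set of $j$ such that $P_j$ is a line bundle. We make three assumptions.

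\begin{enumerate}
\item[(H1)] The $P_j$ generate $K(X)$, and every element of $\bbZ^J$ is a dimension vector.
\item[(H2)] We are given a linear map $\theta_0:\bbZ^J\to\bbZ$ with $\theta_0(\delta)=0$, such that $L=\bigotimes_j\det(P_j)^{-\theta_0(e_j)}$ is ample, and an irrational number $\varepsilon$. Putting $r(E)=L^2\cdot D(E)$ and $\theta=\theta_0+\varepsilon r$, every nonzero proper submodule of every skyscraper sheaf $\cO_x$ has $\theta>0$.
\item[(H3)] $\theta(e_j)>0$ for $j\notin I$.
\end{enumerate}

The number $\varepsilon$ only breaks ties. If the $\cO_x$ are $\theta_0$-stable, any small $\varepsilon$ will do. By Lemma~\ref{lem:num} below, $D(E)$ and the skew form $\langle [E],[F]\rangle=\chi(E,F)$ depend only on dimension vectors.

There are two main families of examples. In both, the $P_j^\vee$ are the tautological bundles, $L$ is the GIT polarisation, and (H1) holds because $A$ is positively graded with semisimple degree zero part.
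\begin{itemize}
\item $A$ is the algebra of a consistent dimer model, and $X$ is the moduli space of stable modules of dimension $(1,\dots,1)$ for a generic $\theta_0$ \cite[Theorem 1.4]{IU1}. Here $I=J$. Every projective crepant resolution of every affine Gorenstein toric threefold arises in this way \cite{IU1,IU2}.
\item $G\subset SL_3(\bbC)$ is finite, $X=G\text{-}\Hilb(\bbC^3)$, $J$ is the set of irreducible representations, and $\theta_0(e_j)=1$ for nontrivial $j$ \cite{BKR}.
\end{itemize}

\begin{definition}
For $i\in I$, let $Z_i=\sum_\gamma e(\Hilb_i^\gamma)\,y^\gamma$, where $\Hilb_i^\gamma$ parametrises the quotients of the module $P_i$ with dimension vector $\gamma$.
\end{definition}

For a dimer model, $Z_i$ counts pyramid partitions with apex $i$ \cite{MR}. For $G$ and the trivial representation, it counts finite $G$-invariant subschemes of $\bbC^3$.

On the side of the resolution, let $I_n(X,\beta)$ be the Hilbert scheme of compact subschemes of dimension at most one, with curve class $\beta$ and holomorphic Euler characteristic $n$. Put
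\[
Z_X(Q,q)=\sum_{\beta,n}e(I_n(X,\beta))\,Q^\beta q^n,\qquad q=y^\delta,\qquad Q^\beta=\prod_j y_j^{-c_1(P_j)\cdot\beta}.
\]
For toric $X$ this series is computed by the topological vertex \cite{MNOP}.

\begin{definition}
For $i\in I$, the \emph{twisted sum} is
\[
V_i=\sum_D y^{[P_i]-[P_i(-D)]}\,Z_X\big(q^{c_1(P_i)-D}Q,\;q\big).
\]
Here $D$ runs over all compact divisors, effective or not, and $(q^CQ)^\beta=q^{C\cdot\beta}Q^\beta$.
\end{definition}

Next we describe the changes of variables. Introduce auxiliary invertible variables $x_j$, and for $\alpha\in\bbZ^J$ define a derivation
\[
\partial_\alpha(x^\kappa y^\gamma)=\big(\kappa\cdot\alpha+\langle\alpha,\gamma\rangle\big)\,x^\kappa y^{\alpha+\gamma}.
\]
These satisfy $[\partial_\alpha,\partial_\beta]=\langle\alpha,\beta\rangle\partial_{\alpha+\beta}$. Write $|\gamma|=\sum_j\gamma_j$. A subset of $\bbZ^J$ is \emph{admissible} if each of its elements either has $\theta>0$ or is a positive multiple of $\delta$, and if for all $K,n$ only finitely many of its elements satisfy $\theta(\gamma)\le K$ and $|\gamma|\le n$. Let $\bbG$ be the group of automorphisms $\exp(\sum h_\alpha\partial_\alpha)$, with $h_\alpha\in\mathbb{Q}$, whose \emph{support} $\{\alpha:h_\alpha\ne0\}$ is admissible.

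\begin{definition}
Let $t$ be the operation $-\otimes L^{-1}$ on $\bbZ^J$, and put $t(\partial_\alpha)=\partial_{t\alpha}$. Put $\rho=-r$ and
\[
\Gamma=\{\alpha: -D(\alpha)\text{ is effective and nonzero}\},\qquad
\Gamma_0=\{\alpha\in\Gamma: 0<\theta(\alpha)<\rho(\alpha)\}.
\]
An element of $\bbG$ is \emph{periodic} if it equals $\sigma\, t(\sigma)\, t^2(\sigma)\cdots$ for some $\sigma\in\bbG$ supported on $\Gamma_0$.
\end{definition}

\begin{theorem}\label{thm:poles}
Assume \textup{(H1)} and \textup{(H2)}, and let $i\in I$. There is exactly one periodic $\Phi$ such that
\[
Z_i^+:=x_i^{-1}\,\Phi(x_iV_i)
\]
contains no negative power of $y_i$. It is independent of $i$, and is obtained from $V_i$ by the recursion \eqref{eq:recursion}. The series $Z_i^+$ is a power series in all the $y_j$.
\end{theorem}

The dual data $(\cP^\vee,-\theta)$ also satisfy (H1) and (H2), and their twisted sum is built from $Z_X(Q^{-1},q)$. Let $Z_i^-$ be the power series which Theorem~\ref{thm:poles} attaches to them.

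\begin{theorem}\label{thm:main}
Assume \textup{(H1)--(H3)}. There is a unique $\Psi=\exp(\sum h_\alpha\partial_\alpha)$, the sum being over nonzero $\alpha\in\bbZ_{\ge0}^J$ with $\theta(\alpha)\le0$, such that $\Psi^{-1}(x_j)=x_j/Z_j^-$ for all $j\in I$. Put $\hat y_j=\Psi(y_j)$. Then for all $i\in I$,
\begin{equation}\label{eq:main}
Z_i(y)=\frac{Z_i^+(\hat y)\,Z_i^-(\hat y)}{M(q)^{e(X)}}.
\end{equation}
If $I=J$, as for dimer models, then $\hat y$ is the power series solution of
\begin{equation}\label{eq:change}
y_j=\hat y_j\prod_{k\in J}Z_k^-(\hat y)^{\langle e_j,e_k\rangle}.
\end{equation}
\end{theorem}

So every $Z_i$ is determined by $Z_X$ and the Chern characters of the $P_j$. In particular, the topological vertex determines the pyramid partition generating function of every consistent dimer model. If there are no compact divisors, then $\Phi=1$ and $\hat y=y$, and for $P_i=\cO_X$ we get back \eqref{eq:young}. In general \eqref{eq:main} is not a product formula, since $\Phi$ is defined recursively. We work with unweighted Euler characteristics throughout. For toric $X$ they differ from the Behrend-weighted invariants by explicit signs \cite{MR,MNOP}. For nonabelian $G$ we do not prove the weighted statement.

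Roughly, the proof runs as follows. We cut the category of modules in two using $\theta$, and each half gives one factor of \eqref{eq:main}. The factor $Z_i^+$ also counts certain rank one sheaves on $X$, which differ from twisted ideal sheaves by sheaves on compact surfaces. These surface sheaves make up $\Phi$. Tensoring by $L$ permutes them, and a high enough twist gives any one of them a dimension vector that no module can have. The resulting pole must cancel, and this determines $\Phi$. Thus the counts of surface sheaves of all ranks, as packaged in $\Phi$, are also determined by $Z_X$.

The closest earlier work is Toda's \cite{To2}. For a threefold containing $\bbP^2$, he expresses the stable pair invariants of the associated orbifold through those of the threefold and the invariants of sheaves on local $\bbP^2$. Our Proposition~\ref{prop:cross} is a wall-crossing formula of the same type. The new points are the treatment of the full series $Z_i$ for arbitrary configurations of compact divisors, and the elimination of the surface invariants. For projective threefolds satisfying a Bogomolov--Gieseker conjecture, Feyzbakhsh and Thomas \cite{FT} recover surface invariants from curve counts by a different method. Sums over twists by divisors appear in \cite{INOV}, and the group $\bbG$ comes from \cite{KS}. A separate approach computes $Z_i$ from the attractor invariants of the quiver, which are known for certain local surfaces \cite{MP,BDLP,Xi}; it does not use $Z_X$.

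\section{Tilting}

We first compare modules with sheaves. We use Serre duality, $\Ext^k(E,F)=\Ext^{3-k}(F,E)^*$, whenever $E$ or $F$ is compact. Write $H^k_A(E)=H^k(X,\cP^\vee\otimes E)$ for the cohomology modules of a complex. Compact complexes are those with finite-dimensional cohomology modules.

\begin{lemma}\label{lem:num}
\textup{(a)} $L\cdot D^2<0$ for every nonzero compact divisor $D$.

\textup{(b)} For compact $E$ and $F$, the quantities $\chi(E,F)$, $[F\otimes L^{-1}]$ and $D(F)$ depend only on $[E]$ and $[F]$.

\textup{(c)} There are linear functions $\lambda,\lambda_j$ such that
\begin{align*}
\theta(\gamma)&=L\cdot\ch_2(\gamma)+\lambda(D(\gamma)), \qquad \theta(t\gamma)=\theta(\gamma)-r(\gamma),\\
(t^k\gamma)_j&=\gamma_j-k\big(\delta_j\theta(\gamma)+\lambda_j(D(\gamma))\big)+\tfrac12\delta_j\,r(\gamma)\,k^2 .
\end{align*}
\end{lemma}

\begin{proof}
A general member of a very ample multiple of $L$ is a smooth surface which $\pi$ maps birationally onto its image. The compact prime divisors cut it in contracted curves with no common component. The intersection form on such curves is negative definite \cite{Mu}, which gives (a).

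By (H1), $\chi(E,F)$ depends on the compact complex $F$ only through $[F]$, for any $E$. Together with the skew symmetry of $\chi$, this gives the first two claims of (b). The numbers $L\cdot D'\cdot D(F)$ are second differences of Euler characteristics of line bundle twists of $F$, and they determine $D(F)$ by (a).

Part (c) follows from Riemann--Roch, which says that $\chi(P_j,F)-\delta_j\ch_3(F)+c_1(P_j)\cdot\ch_2(F)$ is a linear function of $D(F)$.
\end{proof}

In particular $\theta$ vanishes on zero-dimensional sheaves and is positive on one-dimensional compact sheaves. Since $\varepsilon$ is irrational, it is nonzero on two-dimensional compact sheaves.

\begin{definition}
Let $\cM$ be the category of finite-dimensional $A$-modules. Let $\cT\subset\cM$ consist of the modules whose nonzero quotients all have $\theta<0$, and $\cF\subset\cM$ of those whose submodules all have $\theta\ge0$. Let $\cS$ consist of the compact sheaves whose nonzero subsheaves all have $\theta<0$, and $\cR$ of the compact sheaves with no nonzero map to an object of $\cS$.
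\end{definition}

Nonzero sheaves in $\cS$ are pure of dimension two. By Harder--Narasimhan theory, $(\cT,\cF)$ is a torsion pair in $\cM$. So the extension closure $\cB=\langle\cF,\cT[-1]\rangle$ is the heart of a bounded t-structure on compact complexes. The next argument adapts one used for local $\bbP^2$ in \cite{BM}.

\begin{proposition}\label{prop:tilt}
$(\cR,\cS)$ is a torsion pair in the category of compact sheaves, and $\cB=\langle\cS[1],\cR\rangle$. We have $\theta\ge0$ on $\cB$, with equality exactly for the zero-dimensional sheaves.
\end{proposition}

\begin{proof}
By construction $\theta\ge0$ on $\cB$, and an object of $\cB$ with $\theta=0$ is a module. So (H2) implies that each $\cO_x$ is a simple object of $\cB$.

Let $E\in\cB$. Any zero-dimensional sheaf which is a subobject of $E$ is a submodule of $H^0_A(E)$, so there is a maximal one. The quotient $E'$ has $\Hom(\cO_x,E')=0$ for all $x$. By Serre duality, $\Hom(E',\cO_x[k])=0$ unless $0\le k\le2$. Hence $E'$ is locally a complex of vector bundles in degrees $-2,-1,0$. Its cohomology sheaf in degree $-2$ is both torsion-free and compact, so it vanishes.

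Therefore objects of $\cB$ have cohomology sheaves only in degrees $-1$ and $0$. A heart with this property is the tilt $\langle\cS'[1],\cR'\rangle$ at a torsion pair $(\cR',\cS')$ of compact sheaves \cite[Lemma 1.1.2]{Po}.

Since $\theta\ge0$ on $\cR'$, which is closed under quotients, we have $\Hom(\cR',\cS)=0$, and so $\cS\subseteq\cS'$. Conversely, a nonzero sheaf in $\cS'$ has $\theta\le0$. It is not zero-dimensional, because $\cO_x\in\cR'$, so it has $\theta<0$. As $\cS'$ is closed under subsheaves, $\cS'=\cS$. Finally, an object of $\cB$ with $\theta=0$ has no part in $\cS[1]$, so it is a sheaf, and it must be zero-dimensional.
\end{proof}

\begin{lemma}\label{lem:bounded}
For all $K$ and $n$, the sheaves $F\in\cS$ with $\theta(F)\ge-K$ and $|[F]|\ge-n$ form a bounded family.
\end{lemma}

\begin{proof}
Since $F\in\cB[-1]$, its only cohomology modules are $H^1_A(F)$ and $H^2_A(F)$, and $|[F]|=\dim H^2_A(F)-\dim H^1_A(F)$. It is enough to bound $\dim H^2_A(F)$, for then $F$ is an extension of two shifted modules of bounded dimension.

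Only finitely many dimension vectors occur for submodules of the $\cO_x$. So we can choose $\eta>0$ such that (H2) also holds for $\theta'=\theta+\eta r$. Proposition~\ref{prop:tilt} for $\theta'$ gives an exact sequence
\[
0\to F_1\to F\to F_2\to0,
\]
where $F_1$ has cohomology modules only in degrees $0$ and $1$, and $F_2$ is pure with $\theta'(F_2)\le0$. In particular $H^2_A(F)=H^2_A(F_2)$.

Every quotient of $F$ has $\theta\ge\theta(F)\ge-K$. Hence $r(F_2)\le K/\eta$, so the divisors of $F_2$ and of its quotients lie in a finite set. By Lemma~\ref{lem:num}(c), $L\cdot\ch_2$ is bounded below on quotients of $F_2$. Dually, the pure sheaf $F_2^D=\mathcal{E}xt^1(F_2,\cO_X)$ has bounded multiplicity, and $L\cdot\ch_2$ is bounded above on its subsheaves.

Serre duality gives $H^2_A(F_2)^*=H^0(\cP\otimes F_2^D)$, and $\cP$ is a subbundle of a sum of copies of some $L^m$. The Le Potier--Simpson estimate bounds $h^0$ of a pure sheaf in terms of its dimension, multiplicity and maximal slope \cite[\S3.3]{HL}. Applying it to $F_2^D\otimes L^m$ finishes the proof.
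\end{proof}

It follows that the classes $-[F]$ of nonzero $F\in\cS$ form an admissible set. By Proposition~\ref{prop:tilt}, so do the dimension vectors of the nonzero modules in $\cF$.

Given an admissible set and bounds $K,n$, only finitely many nonempty sums of its elements have $\theta\le K$ and $|\cdot|\le n$. Indeed, the summands with $|\cdot|\le0$ come from a finite set on which $\theta>0$, so their number is bounded. This in turn bounds the total size of the remaining summands. Hence the semigroup generated by an admissible set is admissible, and each of its elements has finitely many decompositions. This justifies the products, exponentials and logarithms used in $\bbG$ and below.

\section{Weighting the categories}

We now attach an automorphism to each of these categories. We recall what we need about motivic Hall algebras from \cite[\S\S4--5]{Br1}, using the constant weight function; see \cite{Br2} for modules.

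Fix a smooth projective variety $\bar X$ containing $X$ as a dense open set. We use the Hall algebras of $\cM$ and of coherent sheaves on $\bar X$. Each is spanned over $\mathbb{Q}$ by finite type stacks parametrising objects. The product $S*S'$ parametrises extensions with subobject from $S$ and quotient from $S'$. Let $\bbL$ be the class of the affine line. An element is \emph{regular} if it is a combination of varieties, or equivalently of algebraic spaces, where $\bbL$ and the $[\bbP^n]$ may be inverted in the coefficients.

Regular elements are closed under $*$, and they have an Euler characteristic $e$, which is multiplicative. For varieties $S,S'$, the element $(S*S'-S'*S)/(\bbL-1)$ is regular, with Euler characteristic
\begin{equation}\label{eq:bracket}
\int_{(U,U')\in S\times S'}\big(\hom(U,U')-\ext^1(U,U')+\ext^1(U',U)-\hom(U',U)\big)\,de .
\end{equation}
If $U$ or $U'$ is a compact object on $X$, the integrand is $\chi(U,U')$ by Serre duality. This is the only case we use.

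Give a module $M$ the \emph{degree} $[M]$, and a compact sheaf $F$ the degree $-[F]$. We allow infinite sums whose degrees form an admissible set or, for modules, any set of nonzero dimension vectors. Let $u=\sum u_\alpha$ be such a sum of regular elements. By \eqref{eq:bracket} and the Baker--Campbell--Hausdorff formula, the elements $\exp(u/(\bbL-1))$ form a group, and
\[
g:\ \exp\Big(\frac{u}{\bbL-1}\Big)\longmapsto\exp\Big(\sum_\alpha e(u_\alpha)\,\partial_\alpha\Big)
\]
is a homomorphism. For a category $\cW$, write $1_\cW$ for the stack of its objects and $g(\cW)=g(1_\cW)$. The categories we use are defined by constructible conditions. For $\cS$ this follows from $\cS[1]\subset\cB$, which expresses membership in terms of cohomology modules.

The first part of the next lemma is a case of Joyce's no-poles theorem \cite{Jo}. We include a short proof, which uses a framing identity of the kind found in \cite{ER}.

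\begin{lemma}\label{lem:nopoles}
Let $\cW$ be $\cM$, $\cF$ or $\cS$. Then $(\bbL-1)\log1_\cW$ is regular, so $g(\cW)$ is defined. If $\cW$ is $\cM$ or $\cF$, then
\[
g(\cW)(x_i)=x_i\sum_\gamma e(\cQ_\gamma)\,y^\gamma ,
\]
where $\cQ_\gamma$ parametrises pairs $(M,s)$ such that $M\in\cW$ has degree $\gamma$ and the cokernel of $s:P_i\to M$ has no nonzero map to $\cW$.
\end{lemma}

\begin{proof}
Fix a degree $\gamma$, and consider only the finitely many degrees which occur in decompositions of $\gamma$. Choose an object $O$ such that $\dim\Hom(O,W)$ is a linear function $\ell$ of the degree, for all $W\in\cW$ of these degrees. For modules we can take $O=\cP$ or $O=P_i$. For sheaves we take $O=L^{-n}$ with $n\gg0$, using Lemma~\ref{lem:bounded}.

Let $\cQ$ be the stack of pairs $(W,s)$, with $W\in\cW$ and $s:O\to W$, whose cokernel has no nonzero map to $\cW$. Such pairs have no nontrivial automorphisms, so $\cQ$ is regular. In each case $\cW$ is the torsion-free half of a torsion pair. So for an arbitrary pair $(W,s)$ there is a unique $W'\subseteq W$ with $(W',s)\in\cQ$ and $W/W'\in\cW$, namely the preimage of the torsion part of the cokernel. Writing $\tau$ for the automorphism which multiplies degree $\alpha$ by $\bbL^{\ell(\alpha)}$, we get
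\[
\tau(1_\cW)=\cQ*1_\cW .
\]
Put $\epsilon=\log1_\cW$. The identity becomes $\cQ=\exp(\sum_\alpha\Delta_\alpha)(1)$, where
\[
\Delta_\alpha(f)=\tau(\epsilon_\alpha)*f-f*\epsilon_\alpha=(\bbL^{\ell(\alpha)}-1)\,\epsilon_\alpha*f+[\epsilon_\alpha,f].
\]
If $(\bbL-1)\epsilon_\alpha$ is regular, then $\Delta_\alpha$ preserves regular elements. By induction we may assume this for the proper summands $\alpha$ of $\gamma$. The degree $\gamma$ part of the identity then shows that $(\bbL^{\ell(\gamma)}-1)\epsilon_\gamma$ is regular. For $O=\cP$ or $O=L^{-n}$ we have $\ell(\gamma)>0$, and we may divide by $[\bbP^{\ell(\gamma)-1}]$. This proves the first claim.

Now take $O=P_i$. For regular $f$ of degree $\gamma$, formula \eqref{eq:bracket} gives
\[
e(\Delta_\alpha f)=e\big((\bbL-1)\epsilon_\alpha\big)\,\big(\alpha_i+\langle\alpha,\gamma\rangle\big)\,e(f).
\]
This matches the action of $\partial_\alpha$ on $x_iy^\gamma$, which proves the second claim.
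\end{proof}

In particular $g(\cM)(x_i)=x_iZ_i$. For $\cW=\cF$ we call the pairs in the lemma \emph{stable pairs}. They are the maps $s:P_i\to M$ with $M\in\cF$ and with cokernel in $\cT$.

\section{A bijection between pairs and sheaves}

Fix $i\in I$, write $P=P_i$, and extend $P$ to a line bundle $\bar P$ on $\bar X$.

\begin{definition}
A \emph{framed sheaf} is a coherent sheaf $E$ on $\bar X$ which is isomorphic to $\bar P$ outside a compact subset of $X$. Its \emph{degree} is the dimension vector of the compact class $[\bar P]-[E]$. It is \emph{stable} if $\Hom(\cR,E)=0$ and $\Hom(E,\cS)=0$.
\end{definition}

The condition $\Hom(\cR,E)=0$ says that the torsion subsheaf of $E$ lies in $\cS$. We may take the compact subset to be $\pi^{-1}(W)$ for a finite set $W\subset Y$. Since $Y$ is normal, functions on the complement extend to $\bar X$ and are constant. So the isomorphism with $\bar P$, which we call the framing, is unique up to a scalar.

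\begin{proposition}\label{prop:bijection}
The map $(M,s)\mapsto\Cone(s:\bar P\to M)[-1]$ is a degree-preserving bijection from isomorphism classes of stable pairs to isomorphism classes of stable framed sheaves. These sheaves have only scalar automorphisms.
\end{proposition}

\begin{proof}
The framing lets us pass freely between $X$ and $\bar X$. Consider complexes $E$ on $X$, isomorphic to $P$ outside some $\pi^{-1}(W)$, which satisfy
\begin{equation}\label{eq:window}
\Hom(\cB[k],E)=0\quad(k\ge0),\qquad \Hom(E,\cB[k])=0\quad(k<0).
\end{equation}
We show that both sides of the bijection are described by \eqref{eq:window}.

\emph{Sheaves.} Since $\cB=\langle\cS[1],\cR\rangle$, a sheaf satisfies \eqref{eq:window} exactly when it is stable. For a general $E$, the cohomology sheaves in nonzero degrees are compact, so they lie in $\langle\cB,\cB[-1]\rangle$. If the lowest one were in negative degree, its map to $E$ would violate \eqref{eq:window}. The same goes for the map from $E$ to the highest one, if that were in positive degree. So \eqref{eq:window} forces $E$ to be a sheaf.

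\emph{From pairs to \eqref{eq:window}.} As $P$ is a projective module, Serre duality gives
\begin{equation}\label{eq:depth}
\Ext^k(G,P)=0\qquad\text{for } G\in\cM,\ k\le2 .
\end{equation}
Let $E=\Cone(P\to M)[-1]$ for a stable pair. By \eqref{eq:depth},
\[
\Hom(G[k],E)=\Ext^{-k-1}(G,M)\qquad\text{for } G\in\cM,\ k\ge-1.
\]
This vanishes for $k\ge0$, and also for $k=-1$ if $G\in\cT$. Moreover, $E$ has cohomology modules only in degrees $0$ and $1$, and $H^1_A(E)\in\cT$. So $\Hom(E,G[k])$ vanishes for $k\le-2$, and also for $k=-1$ if $G\in\cF$. Since $\cB=\langle\cF,\cT[-1]\rangle$, these statements give \eqref{eq:window}.

\emph{From \eqref{eq:window} to pairs.} The modules $H^k_A(E)$ with $k\ne0$ are finite-dimensional, and $\cM\subset\langle\cB,\cB[1]\rangle$. Arguing as for sheaves, we find that $H^k_A(E)=0$ for $k\ne0,1$, and that $H^0_A(E)$ has no nonzero finite-dimensional submodule. Also $\Hom(H^1_A(E),\cF)=\Hom(E,\cF[-1])=0$, so $H^1_A(E)\in\cT$.

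By \eqref{eq:depth}, the module $P$ has depth three along $W$. So the framing extends uniquely to a homomorphism $H^0_A(E)\to P$. Its kernel and cokernel are finite-dimensional, and hence it is injective. Applying \eqref{eq:depth} to $G=H^1_A(E)$ shows that it lifts uniquely to a map $E\to P$. The cone $M$ of this map is a finite-dimensional module, and the cokernel of $P\to M$ is $H^1_A(E)$. For $T\in\cT$ we have $\Hom(T,M)=\Hom(T[-1],E)=0$, so $M\in\cF$.

We have produced a stable pair. Rescaling the framing does not change its isomorphism class, and the two constructions are mutually inverse.

Finally, an automorphism of a stable $E$ differs from a scalar by an endomorphism with compact image. This image is a subsheaf of $E$, so it lies in $\cS$. It is also a quotient of $E$, so it is zero.
\end{proof}

Let $\cN$ be the stack of stable framed sheaves. Cones can be formed in families, and a family of complexes whose members are sheaves is a flat family of sheaves. So in each degree $(\bbL-1)\cN$ is the class of the space of stable pairs. By Lemma~\ref{lem:nopoles},
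\begin{equation}\label{eq:N}
g(\cF)(x_i)=x_i\sum_\gamma e\big((\bbL-1)\cN_\gamma\big)\,y^\gamma .
\end{equation}

\section{From ideal sheaves to stable sheaves}

Let $\cI$ be the stack of torsion-free framed sheaves. Taking the double dual shows that such a sheaf is $\bar P(-D)\otimes I_C$, for a unique compact divisor $D$ and a unique compact subscheme $C$ of dimension at most one. Its degree is $[P]-[P(-D)]+[\cO_C\otimes P(-D)]$. This determines $D$ and the numerical class of $C$, so $\cI$ has finite type in each degree. Its automorphisms are scalars. Hence $(\bbL-1)\cI$ is regular, and Riemann--Roch gives
\begin{equation}\label{eq:I}
V_i=\sum_\gamma e\big((\bbL-1)\cI_\gamma\big)\,y^\gamma .
\end{equation}

\begin{lemma}\label{lem:filtration}
Let $E$ be a framed sheaf whose torsion subsheaf lies in $\cS$. There is a unique stable framed subsheaf $E'\subseteq E$ with $E/E'\in\cS$.
\end{lemma}

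\begin{proof}
Consider any $E'\subseteq E$ with $E/E'\in\cS$. We claim that $r(E/E')$ is bounded. Let $T$ and $T'$ be the torsion subsheaves of $E$ and $E'$, and write
\[
E/T=\bar P(-D)\otimes I_C,\qquad E'/T'=\bar P(-D')\otimes I_{C'}.
\]
Let $\gamma$ and $\gamma'$ be the degrees of $E$ and $E'$. Then
\[
\gamma'=[P]-[P(-D')]+[\cO_{C'}\otimes P(-D')]-[T'] .
\]
Now $\theta$ is nonnegative on sheaves of dimension at most one, and nonpositive on both $T'$ and $E/E'$. So
\[
\theta\big([P]-[P(-D')]\big)\le\theta(\gamma')=\theta(\gamma)+\theta(E/E')\le\theta(\gamma).
\]
The left side is $-\frac12L\cdot D'^2$ plus a linear function of $D'$. By Lemma~\ref{lem:num}(a), only finitely many $D'$ are possible. Since $r(E/E')\le r(T)+L^2\cdot(D'-D)$, the claim follows.

Choose $E'$ with $r(E/E')$ maximal. A nonzero map from $E'$ to a sheaf in $\cS$ would have a kernel contradicting maximality. So $E'$ is stable. If $E''$ is another solution, then the maps $E'\to E/E''$ and $E''\to E/E'$ vanish, and so $E'=E''$.
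\end{proof}

Apply the lemma to a torsion-free $E$. By Proposition~\ref{prop:bijection}, the degree of $E$ is the degree of a module in $\cF$ plus the degree of a sheaf in $\cS$. So $V_i-1$ has admissible support, and $\bbG$ acts on $x_iV_i$.

\begin{proposition}\label{prop:cross}
For every $i\in I$, we have $g(\cF)(x_i)=g(\cS)(x_iV_i)$.
\end{proposition}

\begin{proof}
In the Hall algebra of $\bar X$,
\[
\cN*1_\cS=1_\cS*\cI .
\]
Indeed, both sides are the stack of framed sheaves whose torsion subsheaf lies in $\cS$. For the left side this is Lemma~\ref{lem:filtration}, and for the right side it is the torsion filtration. Both sides are finite sums in each degree, by admissibility. Therefore $\cN=\exp(\operatorname{ad}\log1_\cS)(\cI)$.

If $F$ is a compact sheaf of degree $\alpha$ and $E$ is a framed sheaf of degree $\gamma$, then
\[
\chi(F,E)=\chi(F,P)+\langle\alpha,\gamma\rangle=\alpha_i+\langle\alpha,\gamma\rangle .
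\]
So after multiplying by $\bbL-1$ and taking Euler characteristics, \eqref{eq:bracket} turns $\operatorname{ad}\log1_\cS$ into the derivation $\log g(\cS)$. Now use \eqref{eq:N} and \eqref{eq:I}.
\end{proof}

\section{Removing the poles}

Proposition~\ref{prop:cross} shows that $g(\cS)$ turns $V_i$ into a power series. We now show that this property characterises it.

First note that $\sigma\,t(\sigma)\,t^2(\sigma)\cdots$ lies in $\bbG$ for every $\sigma\in\bbG$ supported on $\Gamma_0$. We have $\theta(t^k\alpha)=\theta(\alpha)+k\rho(\alpha)$, and $\rho$ is a positive integer on $\Gamma$. So for $k\ge1$, a bound on $\theta(t^k\alpha)$ bounds $k$, $\theta(\alpha)$ and $D(\alpha)$. By Lemma~\ref{lem:num}(c) it also bounds the difference between $|t^k\alpha|$ and $|\alpha|$, and admissibility follows. The same formula for $\theta(t^k\alpha)$ shows that the sets $t^k\Gamma_0$ are disjoint.

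\begin{lemma}\label{lem:periodic}
$g(\cS)$ is periodic.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:num}(c), $\cS\otimes L^{-1}\subseteq\cS$. Put $\cU=\cS\cap(\cR\otimes L^{-1})$. The torsion pair $(\cR\otimes L^{-1},\cS\otimes L^{-1})$ gives $1_\cS=1_\cU*1_{\cS\otimes L^{-1}}$, and hence
\[
g(\cS)=\sigma\, t(g(\cS)),\qquad \sigma=g(\cU).
\]
A nonzero $U\in\cU$ has $\theta(U)<0<\theta(U\otimes L)=\theta(U)+r(U)$, so its degree lies in $\Gamma_0$. Since $\Gamma_0$ is closed under addition, $\sigma$ is supported on $\Gamma_0$. Now iterate, noting that $t^k(g(\cS))$ is supported where $\theta>k$.
\end{proof}

Fix $i\in I$. Let $\bbG_<$ and $\bbG_\ge$ be the subgroups of $\bbG$ supported where $\alpha_i<0$ and where $\alpha_i\ge0$. Their Lie algebras are complementary. So every $g\in\bbG$ factors uniquely as an element of one times an element of the other, in either order. The factors are found degree by degree, and they are supported in the semigroup generated by the support of $g$. Call $x_if$ \emph{pole-free} if $f-1$ has admissible support and contains no negative power of $y_i$.

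\begin{lemma}\label{lem:polefree}
Let $x_if$ be pole-free and $g\in\bbG$. Then $g(x_if)$ is pole-free if and only if $g\in\bbG_\ge$.
\end{lemma}

\begin{proof}
The group $\bbG_\ge$ preserves pole-free elements. Writing $g=g_\ge g_<$, we may therefore assume that $g=\exp(\sum h_\alpha\partial_\alpha)$ lies in $\bbG_<$. If $g\ne1$, choose $\alpha$ in its support with $(\theta(\alpha),|\alpha|)$ lexicographically minimal. The coefficient of $x_iy^\alpha$ in $g(x_if)$ is $\alpha_ih_\alpha\ne0$, and $\alpha_i<0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poles}]
By Proposition~\ref{prop:cross} and Lemma~\ref{lem:periodic}, $\Phi=g(\cS)$ has all the required properties, and
\begin{equation}\label{eq:half}
x_iZ_i^+=g(\cF)(x_i).
\end{equation}
It remains to recover $\Phi$ from $V_i$.

Write $g(\cS)^{-1}=uv$ with $u\in\bbG_<$ and $v\in\bbG_\ge$. Then $u$ is supported on $\Gamma$, and $u^{-1}(x_iV_i)=v(x_iZ_i^+)$ is pole-free. By Lemma~\ref{lem:polefree}, $u$ is the only element of $\bbG_<$ for which $u^{-1}(x_iV_i)$ is pole-free. So $u$ depends only on $V_i$. Concretely, when $\alpha_i<0$, the vanishing of the coefficient of $x_iy^\alpha$ in $u^{-1}(x_iV_i)$ is a linear equation for the coefficient of $\partial_\alpha$ in $\log u$. Its leading coefficient is $-\alpha_i$, and otherwise it involves only $V_i$ and the coefficients of $\log u$ at proper summands of $\alpha$.

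Now let $\Phi=\sigma\,t(\sigma)\cdots$ be any periodic element such that $\Phi(x_iV_i)$ is pole-free. By Lemma~\ref{lem:polefree}, $\Phi u\in\bbG_\ge$. For $m\ge1$, let $s_m$ be the part of $\log\sigma$ with $\rho=m$. Let $\Phi_{<m}$ be the periodic element built from $\exp(s_1+\dots+s_{m-1})$. Both $\Phi$ and $u$ are supported on $\Gamma$, where $\rho\ge1$. So modulo terms with $\rho>m$,
\[
\log(\Phi u)\equiv\log(\Phi_{<m}u)+\sum_{k\ge0}t^k(s_m).
\]
Take $\alpha\in\Gamma_0$ with $\rho(\alpha)=m$. By Lemma~\ref{lem:num}(c), $(t^k\alpha)_i=-\frac12mk^2+O(k)$, which is negative for large $k$. For any such $k$, the coefficient of $\partial_{t^k\alpha}$ on the left vanishes. Since the sets $t^k\Gamma_0$ are disjoint, we obtain
\begin{equation}\label{eq:recursion}
[\partial_\alpha]\,s_m=-[\partial_{t^k\alpha}]\,\log(\Phi_{<m}u),
\end{equation}
where square brackets extract a coefficient. This determines $s_1,s_2,\dots$ in turn.
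\end{proof}

\section{The full generating function}

It remains to put the two halves together.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\bar\cT\subset\cM$ consist of the modules whose quotients all have $\theta\le0$. Let $\cZ=\bar\cT\cap\cF$. By Proposition~\ref{prop:tilt}, $\cZ$ is the category of zero-dimensional sheaves, and $1_\cZ$ is the part of $1_\cF$ with $\theta=0$. The torsion pair $(\cT,\cF)$ gives $1_\cM=1_\cT*1_\cF$ and $1_{\bar\cT}=1_\cT*1_\cZ$. So $g$ is defined on all these elements, and
\begin{equation}\label{eq:three}
g(\cM)=\Psi\;g(\cZ)^{-1}\,g(\cF),\qquad\text{where }\Psi:=g(\bar\cT).
\end{equation}

The middle factor is supported on multiples of $\delta$, and $\langle\delta,-\rangle=0$. So $g(\cZ)$ fixes the $y_j$, and it multiplies $x_i$ by the part of $Z_i^+$ with $\theta=0$. Since $\Phi$ is supported where $\theta>0$, this is also the part of $V_i$ with $\theta=0$. That part consists of the terms whose degree is a multiple of $\delta$, which forces $D=0$ and $\beta=0$. By Cheah's formula \cite{Ch} it equals
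\[
\sum_n e(\Hilb^nX)\,q^n=M(q)^{e(X)}.
\]

For the first factor we use duality. The bundle $\cP^\vee$ is tilting, with endomorphism algebra $A^{\mathrm{op}}$. On finite-dimensional modules, the functor $R\mathcal{H}om(-,\cO_X)[3]$ is the linear dual $M\mapsto M^*$, by Serre duality. It preserves dimension vectors, divisor classes and skyscraper sheaves, and it negates the skew form. It follows that $(\cP^\vee,-\theta)$ satisfies (H1) and (H2), with the same $L$.

This functor carries $\bar\cT$ to the category $\cF$ of the dual data. It reverses the Hall product, so it preserves logarithms. Writing $\Psi=\exp(\sum h_\alpha\partial_\alpha)$, equation \eqref{eq:half} for the dual data becomes
\[
x_jZ_j^-=\exp\Big(\sum h_\alpha\partial_\alpha^\vee\Big)(x_j),\qquad
\partial^\vee_\alpha(x_jy^\gamma)=\big(\alpha_j-\langle\alpha,\gamma\rangle\big)x_jy^{\alpha+\gamma},
\]
for $j\in I$. But this is exactly how $-\partial_\alpha$ acts on $x_j^{-1}y^\gamma$. Hence $\Psi^{-1}(x_j^{-1})=x_j^{-1}Z_j^-$, that is, $\Psi^{-1}(x_j)=x_j/Z_j^-$.

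These equations determine $\Psi$. The coefficient of $y^\alpha$ in $Z_j^-$ is $\alpha_jh_\alpha$ plus a polynomial in the $h_\beta$ with $|\beta|<|\alpha|$. By (H3), every nonzero $\alpha\in\bbZ^J_{\ge0}$ with $\theta(\alpha)\le0$ has $\alpha_j>0$ for some $j\in I$.

Applying $\Psi$ to the equations gives $\Psi(x_j)=x_jZ_j^-(\hat y)$. Now apply \eqref{eq:three} to $x_i$. Since $\Psi$ is a ring automorphism fixing $q$,
\[
x_iZ_i=\Psi\big(x_iZ_i^+M(q)^{-e(X)}\big)=x_i\,Z_i^-(\hat y)\,Z_i^+(\hat y)\,M(q)^{-e(X)},
\]
which is \eqref{eq:main}. Finally, every $\partial_\alpha$ kills the monomial $y_j\prod_kx_k^{\langle e_j,e_k\rangle}$, so $\Psi$ fixes it. When $I=J$ this is \eqref{eq:change}.
\end{proof}

\section{Three-coloured plane partitions}

We return to the series with which we began, and check some coefficients by hand. Here $X$ is the canonical bundle of $\bbP^2$, and $P_j=\cO(-j)$ for $j=0,1,2$. We have $q=y_0y_1y_2$, $Q=y_1y_2^2$, and
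\[
\langle e_0,e_1\rangle=\langle e_1,e_2\rangle=\langle e_2,e_0\rangle=-3 .
\]
Take $\theta_0(\gamma)=\gamma_1-\gamma_0$, so that $L=\cO(1)$ and $r(\gamma)=\gamma_0-2\gamma_1+\gamma_2$. Take $0<\varepsilon<1/3$. Then (H2) holds, because $\theta(e_1),\theta(e_2)>0$ and each $\cO_x$ is generated at the vertex $0$. The twisted sum is
\[
V_0=\sum_{n\in\bbZ}y_0^{n(3n^2-1)/2}\,y_1^{3n^2(n+1)/2}\,y_2^{3n(n+1)^2/2}\;Z_X(q^{3n}Q,q),
\]
and the one-leg vertex gives
\[
Z_X(Q,q)=M(q)^3\Big(1+\frac{3q}{(1-q)^2}\,Q+O(Q^2)\Big).
\]

The elements of $\Gamma_0$ with $\rho=1$ are $-e_0+n\delta$. Let $a_n$ be their coefficients in $\log\sigma$, and note that $t(-e_0)=(-3,-1,0)$. The parts of $Z_0^+$ with $\theta=1-\varepsilon$ and $\theta=2-\varepsilon$ are
\begin{gather*}
\frac{M(q)^3}{y_0}\Big(1+\sum_n(n-1)a_nq^n\Big),\\
\frac{M(q)^3}{y_0^3y_1}\Big(\frac{3}{(1-q)^2}+\sum_n(n-3)a_nq^n+\frac{3q^3}{(1-q)^2}\sum_n(n-4)a_nq^n\Big).
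\end{gather*}
For the second line to have no pole in $y_0$, its bracket must be $O(q^3)$. This forces $a_n=0$ for $n<0$, and $a_0=1$, $a_1=3$, $a_2=9$.

These are the Euler characteristics of $\Hilb^n\bbP^2$, as they should be. The sheaves in $\cS$ of degree $-e_0+n\delta$ are the ideal sheaves of $n$ points of $\bbP^2$, twisted by $\cO(-3)$. So
\[
\sum a_nq^n=\prod_{m\ge1}(1-q^m)^{-3}=1+3q+9q^2+22q^3+51q^4+\cdots .
\]
With these values the two brackets are $9q^2+44q^3+\cdots$ and $15q^4+\cdots$. Hence $Z_0^+$ contains the terms
\[
9\,y_0y_1^2y_2^2,\qquad 15\,y_0y_1^3y_2^4,\qquad 71\,y_0^2y_1^3y_2^3 .
\]

Now count plane partitions directly. The part of $Z_0$ which is linear in $y_0$ is
\[
y_0\sum_{k=0}^3\binom3k y_1^k(1+y_2)^{k(k+1)/2}.
\]
Since $g(\cM)=g(\cT)g(\cF)$, its terms with $\theta\ge0$ must be those of $Z_0^+$. This confirms the coefficients $9$ and $15$. Its other terms are $y_0+3y_0y_1$, and they give the terms $\partial_{(1,0,0)}+3\partial_{(1,1,0)}$ of $\log g(\cT)$. These act on the terms $20\,y_0y_1^3y_2^3$ and $3\,y_0y_1^2y_2^3$ of $Z_0^+$. So the coefficient of $y_0^2y_1^3y_2^3$ in $Z_0$ should be
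\[
71+1\cdot(1+0)\cdot20+3\cdot(1-3)\cdot3=73 .
\]
There are indeed $73$ plane partitions with these colours: $55$ in which every box has $a+b+c\le3$, and $18$ others.

\section{Future Work}

We end with three questions which the proof leaves open.

\begin{enumerate}
\item For nonabelian $G$, the Behrend-weighted version of Theorem~\ref{thm:main} should follow from the same identities. What is missing is control of the Behrend function on the stack of framed sheaves, since $\bar X$ is not Calabi--Yau. A motivic version would also need compatible orientations on modules and sheaves.

\item Our result is local. For a projective Calabi--Yau orbifold which fails the hard Lefschetz condition, one must also count curves which are not contracted. This presumably requires combining the present argument with the re-expansion of rational functions in \cite{BCR}.

\item For dimer models, \eqref{eq:main} is an identity between series defined by counting boxes, but our proof is geometric. In the conifold case, dimer shuffling carries pyramid partitions to the partitions counted by the vertex \cite{Yo}. It would be good to have such a procedure in general, and with it a combinatorial description of $\Phi$.
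\end{enumerate}

\end{document}
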